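\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\varepsilon}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bQ}{\mathbf{Q}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\eqdef}{\stackrel{\mathrm{def}}{=}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}

\title{The Sharp Dependence on the Dimension\\ in Whitney's Extension Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

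\begin{document}
\maketitle

\begin{abstract}
By Whitney's extension theorem, a compatible family of polynomials of degree at most $k$, indexed by a closed subset of $\R^n$, consists of the Taylor polynomials of a single $C^{k,\alpha}$ function. The seminorm of this function exceeds that of the data by a factor that depends only on $n$ and $s=k+\alpha$. We prove that for every fixed $s>0$ the best such factor is of order $\max\{1,n^{s/2-1}\}$. If $\R^n$ carries the $\ell_p$ norm, $1\le p<\infty$, then it is of order $\max\{1,n^{s/\min\{p,2\}-1}\}$. Among all $n$-dimensional normed spaces, its order of magnitude is smallest for $\ell_2^n$ and largest for $\ell_1^n$. The same statements, with $s=k$, hold for the original $C^k$ form of the theorem.
\end{abstract}

\section{Introduction}

All normed spaces below are real, and $B(x,r)$ is the closed ball of radius $r$ about $x$. The $j$th derivative $D^jF(x)$ of a real-valued function on a normed space $(X,\|\cdot\|)$ is a symmetric $j$-linear form, and $\|D^jF(x)\|$ is the supremum of its absolute value on $j$-tuples of unit vectors. We let $\Pol_k$ be the space of real polynomials on $X$ of degree at most $k$, and we write $t_+\eqdef\max\{t,0\}$. The relation $A\lesssim_s B$ means that $A\le C(s)B$ for some $C(s)\in(0,\infty)$, and $A\asymp_s B$ means that it holds in both directions.

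Fix $s\in(0,\infty)$ and write $s=k+\alpha$, where $k\in\{0,1,2,\ldots\}$ and $\alpha\in(0,1]$. For a $C^k$ function $F$ on the Euclidean space $\ell_2^n$, put
$$
[F]_s\eqdef\sup_{x\ne y}\frac{\|D^kF(x)-D^kF(y)\|}{\|x-y\|^\alpha}.
$$
A \emph{Whitney field} on a nonempty closed set $E$ is a family $\bP=(P_a)_{a\in E}\subseteq\Pol_k$. Its seminorm is
$$
[\bP]_s\eqdef\sup_{\substack{a,b\in E\\ a\ne b}}\ \max_{0\le j\le k}\frac{\|D^j(P_a-P_b)(a)\|}{\|a-b\|^{s-j}}.
$$
We say that $F\in C^k$ \emph{extends} $\bP$ if $P_a$ is the $k$th order Taylor polynomial of $F$ at $a$ for every $a\in E$. In that case $[\bP]_s\le[F]_s$, by Taylor's formula. Whitney's extension theorem~\cite{Whi34,Gla58} (see also~\cite[Chapter~VI]{Ste70}) is the converse: there is a finite $W$ such that every Whitney field with $[\bP]_s<\infty$ has an extension $F$ satisfying
\begin{equation}\label{eq:whitney}
[F]_s\le W[\bP]_s.
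\end{equation}
Let $W_s(n)$ be the infimum of such $W$. It measures how much is lost when the smoothness of a function is certified by comparing its Taylor polynomials two at a time.

The problem studied here is to determine how $W_s(n)$ grows with $n$. It is bounded when $s\le2$, by~\cite{McS34,Wel73,AM21}. Beyond this range, the difficulty was exposed by Wells~\cite{Wel73}, who showed in 1973 that Whitney's theorem fails for $C^3$ functions on Hilbert space. The classical proof gives an upper bound that is exponential in $n$ or worse. Chang~\cite{Cha17} obtained the first polynomial bound for derivatives of all orders, namely $O_k(n^{5k/2})$ for $C^k$ extension, with norms that are defined through partial derivatives. To the best of our knowledge, the correct rate was not known for any $s>2$. We determine it for all $s$.

\begin{theorem}\label{thm:euclid}
For every $s\in(0,\infty)$ and $n\in\N$ we have
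$$
W_s(n)\asymp_s n^{\left(\frac s2-1\right)_+}.
$$
\end{theorem}

For example, the unavoidable loss in extending a function with Lipschitz Hessian is of order $\sqrt n$, and each further derivative costs another factor of $\sqrt n$.

\subsection{The Whitney extension modulus of a normed space}

The above definitions make sense for any norm on $\R^n$, and some non-Euclidean choices are natural. For instance, the norm of $D^jF(x)$ on $\ell_1^n$ is the largest absolute value of a partial derivative of order $j$. We also wish to treat Whitney's original statement, which concerns $C^k$ functions.

\begin{definition}\label{def:moduli}
Let $X$ be a finite dimensional normed space. Define $W_s(X)$ as the infimal constant in~\eqref{eq:whitney} when $\ell_2^n$ is replaced by $X$.

For $k\in\N$, a Whitney field $\bP\subseteq\Pol_k$ on a compact set $E\subseteq X$ is \emph{of class $C^k$} if the quantity
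$$
\e_\bP(t)\eqdef\sup_{\substack{a,b\in E\\ 0<\|a-b\|\le t}}\ \max_{0\le j\le k}\frac{\|D^j(P_a-P_b)(a)\|}{\|a-b\|^{k-j}}
$$
tends to $0$ as $t\to0$ (an empty supremum is $0$). Put
$$
\|\bP\|_{C^k}\eqdef\max\Big\{\sup_{t>0}\e_\bP(t),\ \sup_{a\in E}\max_{j\le k}\|D^jP_a(a)\|\Big\}
\qquad\text{and}\qquad
\|F\|_{C^k}\eqdef\sup_{x\in X}\max_{j\le k}\|D^jF(x)\|.
$$
Let $V_k(X)$ be the infimum of those $V$ such that every such field has an extension $F\in C^k(X)$ with $\|F\|_{C^k}\le V\|\bP\|_{C^k}$.
\end{definition}

Theorem~\ref{thm:euclid} is the case $p=2$ of the following result.

\begin{theorem}\label{thm:general}
For every $s\in(0,\infty)$, $p\in[1,\infty)$ and $n\in\N$ we have
\begin{equation}\label{eq:lp}
W_s(\ell_p^n)\asymp_{s,p}n^{\left(\frac{s}{\min\{p,2\}}-1\right)_+}.
\end{equation}
Moreover, every $n$-dimensional normed space $X$ satisfies
\begin{equation}\label{eq:all spaces}
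n^{\left(\frac s2-1\right)_+}\lesssim_s W_s(X)\lesssim_s n^{(s-1)_+}.
\end{equation}
If $s\in\N$, then~\eqref{eq:lp} and~\eqref{eq:all spaces} also hold with $V_s$ in place of $W_s$.
\end{theorem}

By~\eqref{eq:lp}, the two sides of~\eqref{eq:all spaces} are attained by $\ell_2^n$ and $\ell_1^n$, respectively. The lower bounds in Theorem~\ref{thm:general} come from the following lemma, whose short proof is given in Section~\ref{sec:lower}.

\begin{lemma}\label{lem:lower}
Let $X$ be a finite dimensional normed space, and fix $q\in[1,2]$ and $c\in(0,1]$. Suppose that $u_1,\ldots,u_m\in B(0,1)$ satisfy $\|\sum_{i=1}^my_iu_i\|\ge c\|y\|_{\ell_q^m}$ for all $y\in\R^m$. Then
$$
W_s(X)\ge c^sm^{\left(\frac sq-1\right)_+}\qquad\text{and}\qquad V_k(X)\ge c^km^{\left(\frac kq-1\right)_+}
$$
for every $s\in(0,\infty)$ and $k\in\N$.
\end{lemma}

The upper bounds are governed by the smoothness of the norm. Given $p\in[1,2]$ and $S\in[1,\infty)$, say that $X$ is \emph{$p$-smooth with constant $S$} if
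\begin{equation}\label{eq:smooth}
\forall\,x,h\in X,\qquad\frac{\|x+h\|^p+\|x-h\|^p}{2}\le\|x\|^p+S\|h\|^p.
\end{equation}
Our main result is the following estimate.

\begin{theorem}\label{thm:main}
Fix $p\in[1,2]$, and let $X$ be an $n$-dimensional normed space that is $p$-smooth with constant $S$. For every $s\in(0,\infty)$ there is $C=C(s,p)\in(0,\infty)$ such that
$$
W_s(X)\le CS^Cn^{\left(\frac sp-1\right)_+}.
$$
If $s\in\N$, then the same bound holds for $V_s(X)$.
\end{theorem}

Theorem~\ref{thm:general} follows from these two statements. Indeed, every normed space is $1$-smooth with constant $1$. For $p\in[1,2]$ the space $\ell_p^n$ is $p$-smooth with constant $1$, by Clarkson's inequality, and for $p\in[2,\infty)$ it is $2$-smooth with constant $p-1$; see~\cite{BCL94}. This gives the upper bounds. For the lower bound in~\eqref{eq:lp} when $p\le2$, apply Lemma~\ref{lem:lower} to the standard basis. The remaining lower bounds follow from the proportional Dvoretzky--Rogers factorization of Bourgain and Szarek~\cite{BS88}. Applied to $X^*$ and dualized, it says that every $n$-dimensional space $X$ satisfies the hypothesis of Lemma~\ref{lem:lower} with $q=2$, $m\ge n/2$ and a universal constant $c>0$.

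\begin{remark}\label{rem:other spaces}
The same reasoning shows that $W_s(X)\asymp_{s,S}n^{(s/2-1)_+}$ whenever $X$ is $2$-smooth with constant $S$. By~\cite{BCL94}, this covers the Schatten classes of exponent $p\in[2,\infty)$ and all of their subspaces. Also, an isomorphism of distortion $D$ changes $W_s$ by a factor of at most $D^s$, and $\ell_\infty^n$ is $e$-isomorphic to $\ell_{\log n}^n$. Hence, for $n\ge8$,
\begin{equation}\label{eq:linfty}
n^{\left(\frac s2-1\right)_+}\lesssim_sW_s(\ell_\infty^n)\lesssim_sn^{\left(\frac s2-1\right)_+}(\log n)^{C(s)}.
\end{equation}
\end{remark}

\subsection{Previous work}\label{sec:previous}

Two quite different methods have been used to control the constant in Whitney's theorem.

The first is nonlinear and relies on the order structure of $\R$. It begins with McShane's formula~\cite{McS34}, which gives $W_s(X)=1$ for $s\le1$. Wells~\cite{Wel73} and Le Gruyer~\cite{LeG09} proved the $C^{1,1}$ theorem in Hilbert space. Azagra, Le Gruyer and Mudarra~\cite{ALM18} found a proof by convex envelopes, and Azagra and Mudarra~\cite{AM21} treated H\"older gradients, including on uniformly smooth spaces. So, the dimension-free bound on $W_s(X)$ that Theorem~\ref{thm:main} gives for $s\le p$ is not new. Closely related tools are the Lasry--Lions regularization~\cite{LL86} and Ilmanen's insertion lemma~\cite{Ilm93}. This method yields nothing smoother than a Lipschitz gradient, and the examples of Wells~\cite{Wel73} and of Nemirovskii and Semenov~\cite{NS73} show that in infinite dimensions this is a genuine barrier. Lemma~\ref{lem:lower} is a quantitative obstruction in the spirit of those examples. It is proved by Lindeberg's replacement argument~\cite{Lin22}.

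The second method is linear and relies on averaging. For Lipschitz mappings into Banach spaces it was used by Johnson, Lindenstrauss and Schechtman~\cite{JLS86} and by Lee and Naor~\cite{LN05}, who obtained a loss of order $n$ for general domains and $\sqrt n$ for Euclidean domains, respectively; see~\cite{Nao24} for a thorough treatment. Chang's theorem~\cite{Cha17}, which is the closest predecessor of the present work, is proved by averaging Whitney's operator over translations. Polynomial bounds are also sought in the harder problem in which only the values of the function are prescribed; see~\cite{Fef05,CFI22}. Averaging yields any amount of smoothness, but each derivative costs a factor of $\sqrt n$ in the Euclidean case. Even when it is carried out efficiently, as in Remark~\ref{rem:linear} below, it gives $n^{s/2}$, which misses Theorem~\ref{thm:euclid} by a factor of $n$ when $s\ge2$.

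It is natural to try to obtain the first two derivatives by the first method and the rest by the second. The obstacle is that $[\bP]_s$ does not change when the same polynomial is added to every $P_a$. Thus, when $k\ge2$ the Hessians of the data are not bounded in terms of $[\bP]_s$, and only their differences are controlled. The Lasry--Lions and convex envelope constructions respect the addition of affine functions, but not of polynomials of higher degree. The main step of our proof, Proposition~\ref{prop:least}, is a replacement for these constructions that respects polynomials of any degree. We consider all the functions $u$ such that each $u-P_a$ is bounded, Lipschitz and semiconcave, with constants that grow with the distance from $a$ in a prescribed way. We then show that for the least such function each $u-P_a$ is also semiconvex. The fact that suitable envelopes preserve semiconcavity is familiar from the study of convex envelopes~\cite{KK01} and of discounted stochastic control problems~\cite{Kry80}, and the operator that we use has the form of a dynamic programming step. The additional ingredient is a running cost that compensates for the second differences of the polynomials $P_a$, and which is constructed separately for each increment.

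\subsection{Open questions}

\begin{question}[Linear extension operators]
The extension that we construct depends nonlinearly on the data. By Theorem~\ref{thm:euclid} and Remark~\ref{rem:linear}, for $s\ge2$ the best constant that linear operators can achieve on $\ell_2^n$ lies between constant multiples of $n^{s/2-1}$ and $n^{s/2}$. What is its order of magnitude? In particular, are linear operators asymptotically optimal when $s$ is large?
\end{question}

\begin{question}[The cube]
What is the correct logarithmic factor in~\eqref{eq:linfty}?
\end{question}

\begin{question}[Convex sets]
The sets that witness Lemma~\ref{lem:lower} are finite. What is the growth rate of the best constant in~\eqref{eq:whitney} if $E\subseteq\ell_2^n$ is required to be a convex body?
\end{question}

\section{Geometric preliminaries}\label{sec:prelim}

The case $s\le1$ of Theorem~\ref{thm:main} is McShane's theorem. So, except in Section~\ref{sec:lower}, we fix an integer $k\ge1$, an exponent $p\in[1,2]$ and an $n$-dimensional normed space $X$ that satisfies~\eqref{eq:smooth}. Put
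$$
\kappa\eqdef n^{1/p}.
$$
From now on $A\lesssim B$, or $A=O(B)$, means that $A\le CS^CB$, where $C$ depends only on $k$ and $p$. For $h\in X$ and $u:X\to\R$ write
$$
A_hu(x)\eqdef\frac{u(x+h)+u(x-h)}{2}\qquad\text{and}\qquad\delta_hu\eqdef A_hu-u.
$$

By the polarization formula, a symmetric $j$-linear form $T$ satisfies
\begin{equation}\label{eq:polar}
\|T\|\le\frac{j^j}{j!}\sup_{\|v\|=1}|T(v,\ldots,v)|.
\end{equation}
The coefficients of a univariate polynomial of degree at most $k$ are controlled by its maximum on $[-1,1]$. By restricting to lines and using~\eqref{eq:polar}, we therefore have
\begin{equation}\label{eq:markov}
\forall\,Q\in\Pol_k,\ \forall\,x\in X,\ \forall\,j\ge0,\qquad\|D^jQ(x)\|\lesssim\sup_{B(x,1)}|Q|.
\end{equation}

The following definition records the estimates that our building blocks will satisfy.

\begin{definition}\label{def:regular}
Let $\Omega\subseteq X$ be convex and let $M,r>0$. A function $u$ that is $C^\infty$ near $\Omega$ is \emph{$(M,r)$-regular on $\Omega$} if for all $j\in\{0,\ldots,k+1\}$ and all distinct $x,y\in\Omega$,
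$$
\|D^ju(x)\|\le\frac{M\kappa^{(j-p)_+}}{r^j}\qquad\text{and}\qquad\|Du(x)-Du(y)\|\le\frac{M\|x-y\|^{p-1}}{r^p}.
$$
\end{definition}

Thus $u$ is $(M,1)$-regular on $\Omega$ if and only if $u(\cdot/r)$ is $(M,r)$-regular on $r\Omega$.

\begin{lemma}\label{lem:regular}
Suppose that $u$ is $(M,r)$-regular on $\Omega$.
\begin{enumerate}
\item[(i)] If $\tilde u$ is $(\widetilde M,r)$-regular on $\Omega$, then $u\tilde u$ is $(O(M\widetilde M),r)$-regular on $\Omega$.
\item[(ii)] If $\alpha\in(0,1]$ and $x,y\in\Omega$ satisfy $\|x-y\|\le r$, then
$$
\|D^ku(x)-D^ku(y)\|\le\frac{2M\kappa^{(k+\alpha-p)_+}}{r^{k+\alpha}}\|x-y\|^\alpha.
$$
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $M=\widetilde M=r=1$. Write $t=\|x-y\|>0$. The bounds on $D^j(u\tilde u)$ follow from the Leibniz rule and the inequality
\begin{equation}\label{eq:superadd}
\forall\,i,j\ge0,\qquad(i-p)_++(j-p)_+\le(i+j-p)_+.
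\end{equation}
Since $|u|\le1$ and $\|Du\|\le1$, we have $|u(x)-u(y)|\le\min\{2,t\}\le2t^{p-1}$, and likewise for $\tilde u$. The required H\"older bound for $D(u\tilde u)=uD\tilde u+\tilde uDu$ follows. This proves (i).

If $k\ge2$, then $k\ge p$, so the left hand side of (ii) is at most
$$
\min\big\{2\kappa^{k-p},\kappa^{k+1-p}t\big\}\le2\kappa^{k-p}(\kappa t)^\alpha.
$$
If $k=1$, then it is at most $\min\{t^{p-1},\kappa^{2-p}t\}=\kappa^{1-p}\min\{(\kappa t)^{p-1},\kappa t\}$. This is at most $t^\alpha$ when $\alpha\le p-1$, because $t\le1$, and at most $\kappa^{1-p}(\kappa t)^\alpha$ when $\alpha\ge p-1$.
\end{proof}

We also need a smoothing kernel that preserves polynomials and costs a factor of $\kappa$ per derivative.

\begin{lemma}\label{lem:kernel}
There is $\Psi\in C^\infty(X)$, supported in $B(0,2(k+1)^2)$, such that $Q*\Psi=Q$ for every $Q\in\Pol_k$, and
\begin{equation}\label{eq:kernel}
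\forall\,j\in\{0,\ldots,k+1\},\ \forall\,v\in B(0,1),\qquad\|\partial_v^j\Psi\|_{L_1(X)}\lesssim\kappa^j.
\end{equation}
\end{lemma}

\begin{proof}
Give $X$ the scalar product whose unit ball is the ellipsoid of minimal volume containing $B(0,1)$. Its norm satisfies $|\cdot|\le\|\cdot\|$. By John's theorem~\cite{Joh48}, the identity $I$ is a positive combination of finitely many operators $z\otimes z$ with $|z|=\|z\|=1$. The theorem of Batson, Spielman and Srivastava~\cite{BSS12} says that in any decomposition of $I$ into positive rank one operators, one can retain and reweight at most $4n$ of the terms so that their sum lies between $I$ and $9I$. We thus obtain $m\le4n$, weights $\lambda_1,\ldots,\lambda_m>0$ and vectors $z_1,\ldots,z_m$ with $|z_i|=\|z_i\|=1$ such that
$$
I\preceq\Sigma\eqdef\sum_{i=1}^m\lambda_iz_i\otimes z_i\preceq9I.
$$
Taking traces gives $\sum_i\lambda_i\le9n$. Let $\gamma_1,\ldots,\gamma_m$ be independent standard Gaussians. The random vector $\Gamma=\sum_i\sqrt{\lambda_i}\gamma_iz_i$ has covariance $\Sigma$. Since the $\gamma_i$ are symmetric and $\E|\gamma_i|^p\le1$, we can apply~\eqref{eq:smooth} to one summand at a time to get
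$$
\E\|\Gamma\|^p\le S\sum_{i=1}^m\lambda_i^{p/2}\le S\sum_{i=1}^m(1+\lambda_i)\le13Sn.
$$
Put $R=4(13Sn)^{1/p}\lesssim\kappa$ and let $\phi$ be the density of $\Gamma/R$. By Markov's inequality, $\phi$ assigns mass at least $1/2$ to $B(0,1/2)$. Also,
$$
\|\partial_v\phi\|_{L_1(X)}=R\,\E\big|\langle\Sigma^{-1}v,\Gamma\rangle\big|\le R\langle\Sigma^{-1}v,v\rangle^{1/2}\le R\|v\|.
$$
The integral of $(1-\|x\|)_+\phi(x)$ is at least $1/4$. Hence the probability density $\mu_0$ that is proportional to this function satisfies $\|\partial_v\mu_0\|_{L_1(X)}\le4(R+1)\|v\|$. By mollifying $\mu_0$ we get a $C^\infty$ probability density $\mu$ that obeys the same bound and is supported in $B(0,2)$. Define
$$
\nu\eqdef\mu^{*(k+1)}\qquad\text{and}\qquad\Psi\eqdef\sum_{i=1}^{k+1}(-1)^{i-1}\binom{k+1}{i}\nu^{*i}.
$$
Then~\eqref{eq:kernel} follows by letting each derivative fall on a different factor $\mu$. The operator $LQ=Q-Q*\nu$ lowers the degree of polynomials and annihilates constants. Hence $Q-Q*\Psi=L^{k+1}Q=0$ for every $Q\in\Pol_k$.
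\end{proof}

\subsection{Proof of Lemma~\ref{lem:lower}}\label{sec:lower}

Here $k\ge0$ is arbitrary. Put $\tau=1/(cm^{1/q})$ and define $\Lambda:\R^m\to X$ by $\Lambda y=\tau\sum_iy_iu_i$. Let $J_0$ and $J_1$ be the sets of even and odd elements of $\{0,\ldots,k+1\}$, and let $E_0=\Lambda(J_0^m)$ and $E_1=\Lambda(J_1^m)$. A point of $J_0^m$ and a point of $J_1^m$ differ by at least $1$ in every coordinate, so $\dist(E_0,E_1)\ge1$. Let $\bP$ be the field on $E_0\cup E_1$ that is given by $P_a\equiv0$ on $E_0$ and $P_a\equiv1$ on $E_1$. Then $0<[\bP]_s\le1$ and $\|\bP\|_{C^k}=1$, and $\bP$ is of class $C^k$ because its domain is finite.

Let $F$ be an extension of $\bP$. The weights $2^{-k}\binom{k+1}{j}$ define a probability measure on each of $J_0$ and $J_1$. Take independent random variables $\xi_1,\ldots,\xi_m$ with the former law and $\eta_1,\ldots,\eta_m$ with the latter law, and put
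$$
Z_i=\Lambda(\eta_1,\ldots,\eta_i,\xi_{i+1},\ldots,\xi_m),\qquad i\in\{0,\ldots,m\}.
$$
Then $F(Z_0)=0$ and $F(Z_m)=1$. Write $\Delta_hF=F(\cdot+h)-F$. Conditionally on the variables whose index differs from $i$, the expectation of $F(Z_i)-F(Z_{i-1})$ is a value of $\pm2^{-k}\Delta_{\tau u_i}^{k+1}F$. Summing over $i$ gives
\begin{equation}\label{eq:lindeberg}
\sup_{x\in X}\sup_{\|h\|\le\tau}|\Delta_h^{k+1}F(x)|\ge\frac{2^k}{m}.
\end{equation}
On the other hand,
$$
\Delta_h^{k+1}F(x)=\int_{[0,1]^k}(\Delta_hD^kF)\big(x+(t_1+\cdots+t_k)h\big)(h,\ldots,h)\dd t.
$$
So, the left hand side of~\eqref{eq:lindeberg} is at most $\tau^s[F]_s$, and it is also at most $2\tau^k\|F\|_{C^k}$. Consequently $W_s(X)\ge c^sm^{s/q-1}$, and $V_k(X)\ge c^km^{k/q-1}$ if $k\ge1$. It remains to note that both moduli are at least $1$, since $[F]_s\ge[\bP]_s$ and $\|F\|_{C^k}\ge1$.\qed

\section{A gluing theorem at a single scale}\label{sec:gluing}

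Theorem~\ref{thm:main} rests on the following statement, which takes over the role that partitions of unity on cubes play in the classical proof.

\begin{theorem}\label{thm:gluing}
There is $K=O(1)$, $K\ge1$, with the following property. Suppose that $\emptyset\ne E\subseteq X$ and that $(P_a)_{a\in E}\subseteq\Pol_k$ satisfies
\begin{equation}\label{eq:gluing hyp}
\forall\,a,b\in E,\ \forall\,x\in X,\qquad|P_a(x)-P_b(x)|\le\big(1+\|x-a\|+\|x-b\|\big)^{k+1}.
\end{equation}
Then there is $f\in C^\infty(X)$ such that $f-P_a$ is $(K,1)$-regular on $B(a,6)$ for every $a\in E$.
\end{theorem}

Sections~\ref{sec:adapted} and~\ref{sec:proof} are devoted to the proof of Theorem~\ref{thm:gluing}. We first explain how to combine the different scales.

\subsection{Proof of Theorem~\ref{thm:main} assuming Theorem~\ref{thm:gluing}}

Let $E\subseteq X$ be nonempty and closed, and write $d(x)=\dist(x,E)$. We start with cutoff functions.

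\begin{lemma}\label{lem:cutoff}
For every $r>0$ there is a function $\chi_r$ that is $(O(1),r)$-regular on $X$, equals $1$ on $\{d\le r\}$ and vanishes on $\{d\ge2r\}$.
\end{lemma}

\begin{proof}
By rescaling, it suffices to treat $r=1$. Put $\lambda=4K$. The constant polynomials $P_a\equiv\dist(a,\lambda E)$, indexed by all $a\in X$, satisfy~\eqref{eq:gluing hyp}. Let $f$ be the function that Theorem~\ref{thm:gluing} provides, and define $\varphi(x)=f(\lambda x)/\lambda$. Then $|\varphi-d|\le K/\lambda=1/4$. Moreover, for $j\in\{1,\ldots,k+1\}$ and distinct $x,y\in X$,
$$
\|D^j\varphi(x)\|\lesssim\kappa^{(j-p)_+}\qquad\text{and}\qquad\|D\varphi(x)-D\varphi(y)\|\lesssim\|x-y\|^{p-1}.
$$
(When $\lambda\|x-y\|>6$, the second estimate follows from the first with $j=1$.) Fix $\zeta\in C^\infty(\R)$ that equals $1$ on $(-\infty,5/4]$ and $0$ on $[7/4,\infty)$, and let $\chi_1=\zeta\circ\varphi$. The bounds on $D^j\chi_1$ follow from the chain rule and~\eqref{eq:superadd}. The H\"older bound on $D\chi_1=(\zeta'\circ\varphi)D\varphi$ follows as in Lemma~\ref{lem:regular}(i), since $\zeta'\circ\varphi$ is bounded and $O(1)$-Lipschitz.
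\end{proof}

We shall prove both parts of Theorem~\ref{thm:main} by a single construction. Let $\omega:(0,\infty)\to(0,\infty)$ be nondecreasing, with $\omega(t)/t$ nonincreasing and $\lim_{t\to0}\omega(t)=0$. Suppose that $\bP$ is a Whitney field on $E$ such that for all distinct $a,b\in E$ and all $j\in\{0,\ldots,k\}$,
\begin{equation}\label{eq:omega}
\|D^j(P_a-P_b)(a)\|\le\|a-b\|^{k-j}\omega(\|a-b\|).
\end{equation}
By expanding $D^j(P_a-P_b)$ about $a$, we see that
\begin{equation}\label{eq:taylor}
\|D^j(P_a-P_b)(x)\|\le3t^{k-j}\omega(t)\qquad\text{whenever}\qquad t\ge\|x-a\|+\|x-b\|.
\end{equation}
Fix $r>0$. We use~\eqref{eq:taylor} with $t=r+\|x-a\|+\|x-b\|$, noting that $\omega(t)\le\omega(r)t/r$, to get
$$
|P_a(x)-P_b(x)|\le3r^k\omega(r)\Big(1+\frac{\|x-a\|}{r}+\frac{\|x-b\|}{r}\Big)^{k+1}.
$$
After rescaling, Theorem~\ref{thm:gluing} yields $f_r\in C^\infty(X)$ such that $f_r-P_a$ is $(O(r^k\omega(r)),r)$-regular on $B(a,6r)$ for every $a\in E$.

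Put $\psi_r=\chi_r-\chi_{r/2}$. This function is $(O(1),r)$-regular on $X$ and is supported in $\{r/2\le d\le2r\}$, and $\sum_{r\in2^\Z}\psi_r=1$ on $X\setminus E$. Define
\begin{equation}\label{eq:def F}
F(x)\eqdef\begin{cases}\sum_{r\in2^\Z}\psi_r(x)f_r(x)&\text{if }x\notin E,\\ P_x(x)&\text{if }x\in E.\end{cases}
\end{equation}
Take $x\notin E$, write $\rho=d(x)$, and choose $a\in E$ with $\|x-a\|=\rho$. Near $B(x,\rho/2)$, only the scales $r\in[\rho/4,3\rho]$ contribute to~\eqref{eq:def F}. There are at most four of them, and each satisfies $B(x,\rho/2)\subseteq B(a,6r)$. Since $F-P_a=\sum_r\psi_r(f_r-P_a)$ off $E$, Lemma~\ref{lem:regular}(i) shows that
\begin{equation}\label{eq:F regular}
F-P_a\ \text{ is }\ \big(O(\rho^k\omega(\rho)),\rho\big)\text{-regular on }B(x,\rho/2).
\end{equation}

For $j\in\{0,\ldots,k\}$ let $F_j(x)=D^jF(x)$ if $x\notin E$, and $F_j(x)=D^jP_x(x)$ if $x\in E$. We claim that for every $b\in E$ and $x\in X\setminus\{b\}$,
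\begin{equation}\label{eq:boundary}
\|F_j(x)-D^jP_b(x)\|\lesssim\kappa^{(j-p)_+}\|x-b\|^{k-j}\omega(\|x-b\|).
\end{equation}
If $x\in E$, this follows from~\eqref{eq:omega}. If $x\notin E$, then $\rho=\|x-a\|\le\|x-b\|$, so it follows from~\eqref{eq:F regular} and~\eqref{eq:taylor} with $t=2\|x-b\|$. By~\eqref{eq:boundary}, at every $b\in E$ the function $F_k$ is continuous, and for $j<k$ the function $F_j$ is differentiable with derivative $F_{j+1}(b)$. As $F$ is smooth off $E$, we conclude that $F\in C^k(X)$, that $D^jF=F_j$, and that $F$ extends $\bP$.

To bound $W_s(X)$ for $s=k+\alpha$, we may assume that $[\bP]_s=1$, since if $[\bP]_s=0$ then all the $P_a$ coincide. Thus~\eqref{eq:omega} holds with $\omega(t)=t^\alpha$. Take distinct $x,y\in X$, write $\rho=d(x)$, and choose $a\in E$ with $\|x-a\|=\rho$. Note that $D^kP_a$ is constant. If $\|x-y\|\le\rho/2$, then~\eqref{eq:F regular} and Lemma~\ref{lem:regular}(ii) give
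\begin{equation}\label{eq:holder}
\|D^kF(x)-D^kF(y)\|\lesssim\kappa^{(s-p)_+}\|x-y\|^\alpha.
\end{equation}
Otherwise $x,y\in B(a,3\|x-y\|)$, and~\eqref{eq:holder} follows by applying~\eqref{eq:boundary} at $x$ and at $y$, with $j=k$ and $b=a$. Hence $[F]_s\lesssim\kappa^{(s-p)_+}=n^{(s/p-1)_+}$.

To bound $V_k(X)$, suppose that $E$ is compact and that $\bP$ is of class $C^k$ with $\|\bP\|_{C^k}=1$. Then~\eqref{eq:omega} holds when $\omega$ is the least concave majorant of $t\mapsto\max\{\e_\bP(t),\min\{t,1\}\}$. This function has the properties required above, and $\omega\le1$. If $d(x)\le2$ and $a\in E$ is a nearest point to $x$, then $\|D^jP_a(x)\|\lesssim1$ by Taylor expansion about $a$. So,~\eqref{eq:boundary} gives $\|D^jF(x)\|\lesssim\kappa^{(j-p)_+}$ for $j\le k$. By the Leibniz rule and~\eqref{eq:superadd}, the extension $\chi_1F$ of $\bP$ satisfies $\|\chi_1F\|_{C^k}\lesssim\kappa^{(k-p)_+}=n^{(k/p-1)_+}$.\qed

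\begin{remark}\label{rem:linear}
Dispensing with Theorem~\ref{thm:gluing} in the definition of $f_r$ produces a linear extension operator. Let $\pi:X\to E$ be a Borel nearest point map, and let $f_r$ be the convolution of $x\mapsto P_{\pi(x)}(x)$ with $r^{-n}\Psi(\cdot/r)$. By~\eqref{eq:taylor} and Lemma~\ref{lem:kernel}, we have $\|D^j(f_r-P_a)\|\lesssim\kappa^jr^{k-j}\omega(r)$ on $B(a,6r)$ for $j\le k+1$. The function~\eqref{eq:def F} is now linear in $\bP$, and the above argument applies with $\kappa^j$ in place of $\kappa^{(j-p)_+}$. The resulting operator has norm $O(n^{s/p})$ in the H\"older case and $O(n^{k/p})$ in the $C^k$ case.
\end{remark}

\section{Preliminaries on one-sided regularity}\label{sec:adapted}

We shall measure errors by means of the weights
$$
w(x)\eqdef\big(1+\|x\|^p\big)^{\frac{k+1}{p}}\qquad\text{and}\qquad w_a(x)\eqdef w(x-a).
$$
Note that $1\le w(x)\le(1+\|x\|)^{k+1}\le2^{k+1}w(x)$. In particular,
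\begin{equation}\label{eq:slow}
\|x-y\|\le2\implies w(y)\lesssim w(x).
\end{equation}

\begin{lemma}\label{lem:weight}
There is $C_0=O(1)$, $C_0>0$, such that for every $x\in X$ and $h\in B(0,1)$,
$$
|w(x+h)-w(x)|\le C_0\|h\|w(x)\qquad\text{and}\qquad\delta_hw(x)\le C_0\|h\|^pw(x).
$$
\end{lemma}

\begin{proof}
Write $\beta=(k+1)/p$, $t=1+\|x\|^p$ and $t_\pm=1+\|x\pm h\|^p$. Then
$$
|t_\pm-t|\le p(1+\|x\|)^{p-1}\|h\|\le4t\|h\|.
$$
Thus $t_\pm\le5t$, and by symmetry $t\le5t_\pm$. Taylor's formula therefore gives
$$
\big|t_\pm^\beta-t^\beta-\beta t^{\beta-1}(t_\pm-t)\big|\lesssim t^\beta\|h\|^2\le t^\beta\|h\|^p.
$$
This implies the first assertion. For the second, average over the two signs and use the inequality $\frac12(t_++t_-)-t\le S\|h\|^p$, which is~\eqref{eq:smooth}.
\end{proof}

Fix a nonempty set $E\subseteq X$. Linear operations on families $\bQ=(Q_a)_{a\in E}\subseteq\Pol_k$ are performed termwise; for example, $A_h\bQ=(A_hQ_a)_{a\in E}$.

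\begin{definition}\label{def:adapted}
Let $\lambda,M>0$. A family $\bQ=(Q_a)_{a\in E}\subseteq\Pol_k$ is \emph{$\lambda$-coherent} if $|Q_a-Q_b|\le\lambda(w_a+w_b)$ on $X$ for all $a,b\in E$. A function $u:X\to\R$ is \emph{$M$-adapted to $\bQ$} if for all $a\in E$, $x\in X$ and $v\in B(0,1)$,
\begin{align}
|(u-Q_a)(x)|&\le Mw_a(x),\label{eq:A0}\\
(u-Q_a)(x+v)-(u-Q_a)(x)&\le M\|v\|w_a(x),\label{eq:A1}\\
\delta_v(u-Q_a)(x)&\le M\|v\|^pw_a(x).\label{eq:A2}
\end{align}
\end{definition}

It is important that~\eqref{eq:A2} is only an upper bound. This is what makes the first of the following stability properties possible.

\begin{lemma}\label{lem:stability}
Adapted functions have the following properties.
\begin{enumerate}
\item[(i)] The pointwise infimum of a nonempty family of functions that are $M$-adapted to $\bQ$ is $M$-adapted to $\bQ$.
\item[(ii)] If $u_1,\ldots,u_m$ are such that $u_i$ is $M_i$-adapted to $\bQ_i$, and $\theta_1,\ldots,\theta_m\ge0$, then $\sum_i\theta_iu_i$ is $(\sum_i\theta_iM_i)$-adapted to $\sum_i\theta_i\bQ_i$.
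\item[(iii)] If $u$ is $M$-adapted to $\bQ$ and $\|h\|\le1$, then $A_hu$ is $(1+C_0\|h\|^p)M$-adapted to $A_h\bQ$.
\end{enumerate}
\end{lemma}

\begin{proof}
The infimum $u$ in (i) clearly satisfies~\eqref{eq:A0}, so it is finite. Given $x\in X$ and $\e>0$, choose a member $\tilde u$ of the family with $\tilde u(x)\le u(x)+\e$. Since $u\le\tilde u$ at $x\pm v$, the left hand sides of~\eqref{eq:A1} and~\eqref{eq:A2} for $u$ exceed those for $\tilde u$ by at most $\e$. This proves (i), and (ii) is immediate. For (iii), apply $A_h$ in the variable $x$ to each of the three inequalities. The operator $A_h$ preserves order and commutes with translations, and $A_hw_a\le(1+C_0\|h\|^p)w_a$ by Lemma~\ref{lem:weight}.
\end{proof}

By~\eqref{eq:markov} and~\eqref{eq:slow}, if $\bQ$ is $\lambda$-coherent then the first and second derivatives of $Q_b-Q_a$ are $O(\lambda(w_a(x)+w_b(x)))$ on $B(x,1)$. So, for every $x\in X$ and $v\in B(0,1)$,
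\begin{equation}\label{eq:coherent}
\begin{split}
|(Q_b-Q_a)(x+v)-(Q_b-Q_a)(x)|&\lesssim\lambda\|v\|\big(w_a(x)+w_b(x)\big),\\
|\delta_v(Q_b-Q_a)(x)|&\lesssim\lambda\|v\|^2\big(w_a(x)+w_b(x)\big).
\end{split}
\end{equation}
Adapted functions can now be produced by a variant of McShane's formula.

\begin{lemma}\label{lem:mcshane}
Every $\lambda$-coherent family $\bQ$ admits a function that is $O(\lambda)$-adapted to it.
\end{lemma}

\begin{proof}
We may assume that $\lambda=1$. Define $u=\inf_{b\in E}(Q_b+2w_b)$, and fix $a\in E$. By coherence,
\begin{equation}\label{eq:competitor}
\forall\,b\in E,\qquad\phi_b\eqdef Q_b-Q_a+2w_b\ge w_b-w_a.
\end{equation}
Since $u-Q_a=\inf_b\phi_b$ and $\phi_a=2w_a$, we get $-w_a\le u-Q_a\le2w_a$, which gives~\eqref{eq:A0}.

Fix $x\in X$ and $\e\in(0,1]$, and choose $b\in E$ with $\phi_b(x)\le(u-Q_a)(x)+\e$. Then $\phi_b(x)\le3w_a(x)$, so $w_b(x)\le4w_a(x)$ by~\eqref{eq:competitor}. Hence~\eqref{eq:coherent} and Lemma~\ref{lem:weight} show that for $v\in B(0,1)$,
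$$
\phi_b(x+v)-\phi_b(x)\lesssim\|v\|w_a(x)\qquad\text{and}\qquad\delta_v\phi_b(x)\lesssim\|v\|^pw_a(x).
$$
As $u-Q_a\le\phi_b$ everywhere, the same upper bounds hold for $u-Q_a$ up to an additive error of $\e$. Letting $\e\to0$ proves~\eqref{eq:A1} and~\eqref{eq:A2}.
\end{proof}

\section{Proof of Theorem~\ref{thm:gluing}}\label{sec:proof}

The following proposition turns the one-sided estimate~\eqref{eq:A2} into a two-sided one. Its constants do not depend on the dimension.

\begin{proposition}\label{prop:least}
Let $\bP=(P_a)_{a\in E}\subseteq\Pol_k$ be $1$-coherent. There is $g:X\to\R$ such that for all $a\in E$, $x\in X$ and $h\in B(0,1)$, the function $u=g-P_a$ satisfies
\begin{equation}\label{eq:two sided}
|u(x)|\lesssim w_a(x),\qquad|u(x+h)-u(x)|\lesssim\|h\|w_a(x),\qquad|\delta_hu(x)|\lesssim\|h\|^pw_a(x).
\end{equation}
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:mcshane}, there is a function $G$ that is $C_1$-adapted to $\bP$, where $C_1=O(1)$. If $0<\|h\|\le1$, then the second estimate in~\eqref{eq:coherent} shows that the family $-\delta_h\bP=\bP-A_h\bP$ is $O(\|h\|^p)$-coherent. So, by Lemma~\ref{lem:mcshane} again, there is a function $c_h$ that is $C_2\|h\|^p$-adapted to $\bP-A_h\bP$, where $C_2=O(1)$ does not depend on $h$. No regularity of $c_h$ in $h$ will be needed. Put
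$$
M\eqdef2(C_0+1)C_1+C_2,
$$
and let $g$ be the pointwise infimum of all the functions that are $M$-adapted to $\bP$. This family contains $G$, so $g$ is itself $M$-adapted to $\bP$ by Lemma~\ref{lem:stability}(i). This gives the first estimate in~\eqref{eq:two sided}. It also gives the second, by applying~\eqref{eq:A1} to the pairs $(x,h)$ and $(x+h,-h)$ and using~\eqref{eq:slow}. In view of~\eqref{eq:A2}, it remains to bound $\delta_h(g-P_a)$ from below.

Write $t=\|h\|^p\in(0,1]$ and $\theta=(C_0+1)t$. If $\theta>1$, then~\eqref{eq:A0} and~\eqref{eq:slow} give $|\delta_h(g-P_a)|\lesssim w_a\lesssim tw_a$. We may therefore assume that $\theta\le1$. Consider the function
$$
\tilde g\eqdef(1-\theta)A_hg+\theta A_hG+c_h.
$$
By parts (ii) and (iii) of Lemma~\ref{lem:stability}, it is $\widetilde M$-adapted to the family
$$
(1-\theta)A_h\bP+\theta A_h\bP+(\bP-A_h\bP)=\bP,
$$
where $\widetilde M=(1+C_0t)\big((1-\theta)M+\theta C_1\big)+C_2t$. Since $(1+C_0t)(1-\theta)\le1-t$ and $1+C_0t\le2$,
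$$
\widetilde M\le(1-t)M+t\big(2(C_0+1)C_1+C_2\big)=M.
$$
Thus $\tilde g$ competes in the infimum that defines $g$, and therefore
$$
g\le\tilde g=A_hg+\theta A_h(G-g)+c_h.
$$
After adding $\delta_hP_a-A_hg$ to both sides, this becomes
\begin{equation}\label{eq:semiconvex}
-\delta_h(g-P_a)\le\theta A_h(G-g)+(c_h+\delta_hP_a).
\end{equation}
By~\eqref{eq:A0} we have $|G-g|\le2Mw_a$ and $|c_h+\delta_hP_a|\le C_2tw_a$. Also, $A_hw_a\le2w_a$. So, the right hand side of~\eqref{eq:semiconvex} is at most $(4(C_0+1)M+C_2)tw_a\lesssim\|h\|^pw_a$, as required.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
The assumption~\eqref{eq:gluing hyp} implies that $\bP$ is $4^{k+1}$-coherent. After dividing by this constant, Proposition~\ref{prop:least} yields a locally Lipschitz function $g$ that satisfies~\eqref{eq:two sided}. With $\Psi$ as in Lemma~\ref{lem:kernel}, define
$$
f\eqdef g*\Psi\in C^\infty(X).
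$$
Fix $a\in E$, and write $u=g-P_a$ and $U=f-P_a$. Since $\Psi$ preserves polynomials, $U=u*\Psi$. We have $w_a\lesssim1$ on $B(a,2(k+1)^2+9)$. So,~\eqref{eq:two sided} and the case $j=0$ of~\eqref{eq:kernel} imply that
\begin{equation}\label{eq:U}
\forall\,x\in B(a,8),\ \forall\,h\in B(0,1),\qquad|U(x)|\lesssim1,\quad\|DU(x)\|\lesssim1,\quad|\delta_hU(x)|\lesssim\|h\|^p.
\end{equation}
This gives the bounds on $D^jU$ that Definition~\ref{def:regular} requires for $j\in\{0,1\}$.

Next, fix $j\in\{2,\ldots,k+1\}$ and a unit vector $v\in X$. Average $u$ in the direction $v$ at scale $1/\kappa$, by setting
$$
\bar u(x)\eqdef\int_{-1}^1(1-|\sigma|)\,u\Big(x+\frac{\sigma v}{\kappa}\Big)\dd\sigma.
$$
The triangular weight is even and has integral $1$, and its distributional second derivative is the second difference. Hence
$$
\bar u-u=\int_{-1}^1(1-|\sigma|)\,\delta_{\sigma v/\kappa}u\dd\sigma\qquad\text{and}\qquad\partial_v^2\bar u=2\kappa^2\delta_{v/\kappa}u.
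$$
By~\eqref{eq:two sided} we therefore have $|\bar u-u|\lesssim\kappa^{-p}w_a$ and $|\partial_v^2\bar u|\lesssim\kappa^{2-p}w_a$. Together with~\eqref{eq:kernel}, this shows that on $B(a,6)$,
$$
|\partial_v^jU|\le\big|(u-\bar u)*\partial_v^j\Psi\big|+\big|(\partial_v^2\bar u)*\partial_v^{j-2}\Psi\big|\lesssim\kappa^{-p}\kappa^j+\kappa^{2-p}\kappa^{j-2}=2\kappa^{j-p}.
$$
By~\eqref{eq:polar}, it follows that $\|D^jU\|\lesssim\kappa^{j-p}$ on $B(a,6)$.

It remains to show that $\|DU(x)-DU(y)\|\lesssim\|x-y\|^{p-1}$ for distinct $x,y\in B(a,6)$. If $p=1$ or $\|x-y\|>1/2$, this follows from the bound on $DU$ in~\eqref{eq:U}. So, assume that $p>1$ and $\|x-y\|\le1/2$. For $z\in B(a,6)$ and $h\in B(0,1)$, a telescoping sum gives
$$
R(z,h)\eqdef U(z+h)-U(z)-DU(z)h=\sum_{i=1}^\infty2^i\big(\delta_{2^{-i}h}U\big)(z+2^{-i}h).
$$
By~\eqref{eq:U} we get $|R(z,h)|\lesssim\sum_{i\ge1}2^{i(1-p)}\|h\|^p\lesssim\|h\|^p$. Hence, for every $h\in X$ with $\|h\|=\|x-y\|$,
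$$
\big|\big(DU(y)-DU(x)\big)h\big|=\big|R(x,y-x+h)-R(x,y-x)-R(y,h)\big|\lesssim\|x-y\|^p.
$$
This is the desired H\"older estimate, so $f-P_a$ is $(O(1),1)$-regular on $B(a,6)$.
\end{proof}

\end{document}
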